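\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\DeclareMathOperator{\tr}{tr}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\spin}{\mathfrak{s}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\bos}{\mathrm{bos}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\corr}{\mathrm{corr}}
\newcommand{\no}[1]{{:}#1{:}}
\newcommand{\pf}{\noindent\textbf{Proof:} }
\newcommand{\eop}{\hfill$\square$\medskip}
\allowdisplaybreaks

\begin{document}
\title{The Random Phase Approximation for the Electron Gas:\\ From the Mean-Field Regime to the Thermodynamic Limit}
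\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the correlation energy per particle of the three-dimensional electron gas on a torus is $A\log r_s+B+O(r_s^{\theta})$ as $r_s\to0$, with the constants $A,B$ predicted by Gell-Mann and Brueckner and some $\theta>0$. The estimate is uniform over all closed-shell particle numbers $N\ge r_s^{-3/2-\gamma}$, so it holds in the thermodynamic limit. In the mean-field regime we reduce the error in the ground state energy to $O(k_F^{\epsilon})$ for regular potentials and to $O(k_F^{1/2+\epsilon})$ for the Coulomb potential.
\end{abstract}

\tableofcontents

\section{Introduction}

At high density the electron gas is weakly coupled, but its energy has no power series in the coupling, because the long range of the Coulomb force makes the second-order term diverge. The random phase approximation (RPA) of Bohm and Pines \cite{BP} describes the screening that removes this divergence. After work of Macke \cite{Ma}, Gell-Mann and Brueckner \cite{GB} summed the ring diagrams, added the second-order exchange diagram, and predicted that the correlation energy per electron is
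\begin{equation}\label{eq:GMB}
A\log r_s+B+o(1),\qquad r_s\to0,
\end{equation}
where $r_s$ is the Wigner--Seitz radius. Sawada, Brueckner, Fukuda and Brout \cite{SBFB} recovered the ring sum by treating particle-hole pairs as bosons. In the thermodynamic limit, Graf and Solovej \cite{GS} justified the two Hartree--Fock terms, of order $r_s^{-2}$ and $r_s^{-1}$, which precede \eqref{eq:GMB}.

\medskip
Rigorous work on the RPA has mostly concerned the mean-field regime, in which the volume is fixed and the coupling constant is the inverse Fermi momentum $k_F^{-1}$. After \cite{HPR,BNPSS1,BNPSS2}, the correlation energy, which is of order $k_F$, was computed in \cite{CHN1,BPSS} for potentials with $\hat V\ge0$ and $\sum_k|k|\hat V_k<\infty$. The error in the theorem of Christiansen, Hainzl and Nam \cite{CHN1} is $O(k_F^{1-1/94+\epsilon})$. The same authors then treated Coulomb-type potentials \cite{CHN2,CHN3}, with error $O(k_F^{5/6+\epsilon})$, and obtained a lower bound for couplings $k_F^{-\beta}$ with $\beta>11/12$. Recently Benedikter, Lill, Porta and Schlein \cite{BLPS} proved an RPA upper bound in the thermodynamic limit, for $0\le\hat V\in C_c^\infty(\mathbb R^3)$ with mean-field coupling.

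\medskip
In this paper we prove \eqref{eq:GMB}, as an upper and a lower bound, for the unscaled Coulomb interaction and uniformly in the volume. The same method improves the mean-field error estimates.

\subsection{Model}

We consider $N$ fermions with $\spin\ge1$ spin states on the torus $[0,2\pi]^3$, with Hamiltonian
\begin{equation}
H_N=-\sum_{a=1}^N\Delta_{x_a}+g\sum_{a<b}V(x_a-x_b),\qquad V(x)=\frac1{(2\pi)^3}\sum_{k\in\Z^3\setminus\{0\}}\hat V_ke^{\ii k\cdot x},
\end{equation}
where $g>0$ and $\hat V_k=\hat V_{-k}\ge0$. As in \cite{CHN1}, the Fermi ball is completely filled: $N=\spin\,|\{k\in\Z^3:|k|\le k_F\}|$. We write $\Omega$ for the Fermi state and $E_\FS=\langle\Omega,H_N\Omega\rangle$. Replacing $k_F^2$ by $\lfloor k_F^2\rfloor+\frac12$ at fixed $g$ does not change $H_N$, so we assume $k_F^2\in\mathbb N+\frac12$.

The mean-field regime is $g=k_F^{-1}$. The electron gas on a torus of side $\ell$ with a neutralizing background is described, in Rydberg units, by $(2\pi/\ell)^2H_N$ with $\hat V_k=4\pi|k|^{-2}$ and $g=\ell/\pi$. (We omit the Madelung constant, which is $O(1/\ell)$ per particle.) Define $r_s$ by $\frac{4\pi}3r_s^3N=\ell^3$. The correlation energy per particle is
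\begin{equation}
\varepsilon_c(N,r_s)=\frac{(2\pi)^2}{N\ell^2}\big(\inf\sigma(H_N)-E_\FS\big).
\end{equation}

From now on we divide momenta by $k_F$ and energies by $k_F^2$. Momenta then lie in $\Lambda=k_F^{-1}\Z^3$, the Fermi sphere has radius $1$, and we put $\Lambda_*=\Lambda\setminus\{0\}$ and $\nu=k_F^3$. A \emph{mode} $j$ is a momentum together with a spin label. The modes $j-k$ and $-j$ have the same spin as $j$. The letter $p$ denotes a mode outside the Fermi ball (a particle) and $h$ a mode inside (a hole). With the usual annihilation operators $c_j$, let
\[
a_p=c_p,\quad a_h=c_h^*,\quad n_j=a_j^*a_j,\quad \cN=\sum_jn_j,\quad H_0=\sum_j\big||j|^2-1\big|\,n_j .
\]
Colons denote normal ordering with respect to the $a_j$. On the $N$-particle space, $\sum_pn_p=\sum_hn_h$. For $k\in\Lambda_*$ define
\[
L_k=\{p:|p-k|\le1<|p|\},\qquad \lambda_{k,p}=|p|^2-|p-k|^2,\qquad b_{k,p}=c_{p-k}^*c_p\quad(p\in L_k),
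\]
and split the density as
\[
\rho_k=\sum_jc_{j-k}^*c_j=B_k+B_{-k}^*+D_k,\qquad B_k=\sum_{p\in L_k}b_{k,p}.
\]
Thus $D_k$ contains the terms in which $j$ and $j-k$ lie on the same side of the Fermi sphere. With $w_k=g(2\pi)^{-3}k_F^{-2}\hat V_{k_Fk}$ we have
\begin{equation}\label{eq:H}
\cH:=k_F^{-2}(H_N-E_\FS)=H_0+W(w),\qquad W(w)=\frac12\sum_{k\in\Lambda_*}w_k\big(\rho_k^*\rho_k-|L_k|\big).
\end{equation}
For the Coulomb potential $w$ equals
\begin{equation}\label{eq:alpha}
w_k^C=\frac{\alpha}{\nu|k|^2},\qquad \alpha=\frac g{2\pi^2k_F}.
\end{equation}
For the electron gas $\alpha=(\pi^2p_F)^{-1}$, where $p_F=2\pi k_F/\ell=c_Fr_s^{-1}(1+O(k_F^{-1}))$ and $c_F=(9\pi/2\spin)^{1/3}$. The mean-field regime therefore corresponds to $\alpha\sim k_F^{-2}$, that is, $N\sim r_s^{-3/2}$. The thermodynamic limit is $k_F\to\infty$ at fixed $r_s$.

\subsection{Random Phase Approximation}

Let $F(x)=\log(1+x)-x$ and $\Pi_k(t)=2w_k\sum_{p\in L_k}\lambda_{k,p}/(\lambda_{k,p}^2+t^2)$. The predicted ground state energy of $\cH$ is $E_\corr(w)=E_\bos(w)+E_\ex(w)$, where
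\begin{equation}\label{eq:Ecorr}
E_\bos(w)=\frac1{2\pi}\sum_{k\in\Lambda_*}\int_0^\infty F(\Pi_k(t))\,dt,\qquad
E_\ex(w)=\frac12\sum_{k\in\Lambda_*}\ {\sum_{p,q\in L_k}}'\frac{w_kw_{p+q-k}}{\lambda_{k,p}+\lambda_{k,q}} .
\end{equation}
The prime means that $p$ and $q$ have the same spin. The quantity $k_F^2E_\bos(w)$ is the correlation energy of \cite{CHN1}.

Replacing the sums by integrals and expanding in $r_s$ gives the constants in \eqref{eq:GMB}. Let $I_0(u)=1-u\arctan(1/u)$, and for $\kappa>0$ let
\[
I_\kappa(u)=\frac1{2\kappa}\int_0^\infty\Big[\big(1-(y-\tfrac\kappa2)^2\big)_+-\big(1-(y+\tfrac\kappa2)^2\big)_+\Big]\frac{y\,dy}{y^2+u^2}.
\]
Then $A=\spin(1-\log2)/\pi^2$ and
\begin{align}
B={}&\frac{3\spin}{\pi^3}\bigg[\int_0^\infty I_0^2\Big(\log\frac{2\spin I_0}{\pi c_F}-\frac12\Big)du-2\int_0^\infty\frac{d\kappa}\kappa\int_0^\infty\big(I_\kappa^2-1_{\kappa<1}I_0^2\big)du\bigg]\nonumber\\
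&+\frac3{16\pi^5}\int_{\mathbb R^3}dk\iint_{\substack{|p-k|\le1<|p|\\|q-k|\le1<|q|}}\frac{dp\,dq}{|k|^2\,|p+q-k|^2\;k\cdot(p+q-k)} .\label{eq:B}
\end{align}
The last line is the second-order exchange energy. It equals $\frac13\log2-\frac3{2\pi^2}\zeta(3)$ by \cite{OMS}. For $\spin=2$ the numerical values are $A\approx0.0622$ and $B\approx-0.094$.

\subsection{Main Results}

\begin{thm}[Gell-Mann--Brueckner Formula]\label{thm:main}
For every $\spin\ge1$ and $\gamma>0$ there are $\theta,r_0,C>0$ such that
\[
\big|\varepsilon_c(N,r_s)-A\log r_s-B\big|\le Cr_s^\theta
\]
for all $r_s\le r_0$ and all closed-shell particle numbers $N\ge r_s^{-3/2-\gamma}$.
\end{thm}

The energy per particle of the Fermi state converges as $N\to\infty$ to the usual Hartree--Fock value. Hence we obtain the following.

\begin{cor}[Thermodynamic Limit]
Let $E(N,r_s)$ be the ground state energy of the electron gas on the torus. There is $\theta>0$ such that, for small $r_s$ and along closed shells,
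\[
\limsup_{N\to\infty}\bigg|\frac{E(N,r_s)}N-\Big(\frac{3c_F^2}{5r_s^2}-\frac{3c_F}{2\pi r_s}+A\log r_s+B\Big)\bigg|\le Cr_s^\theta .
\]
\end{cor}

Theorem \ref{thm:main} also covers the Coulomb potential with coupling $g=k_F^{-\beta}$ for every $-1<\beta<1$. At the endpoint $\beta=1$ the lattice sums \eqref{eq:Ecorr} have to be kept.

\begin{thm}[Mean-Field Regime]\label{thm:mf}
Let $\spin=1$, $g=k_F^{-1}$ and $\epsilon>0$. The following hold as $k_F\to\infty$.
\begin{enumerate}
\item[(a)] If $\sum_k|k|\hat V_k<\infty$, then $H_N\ge E_\FS+k_F^2E_\bos(w)-Ck_F^\epsilon(k_F^{-1}\cN+1)$ and
\[
\inf\sigma(H_N)=E_\FS+k_F^2E_\bos(w)+O(k_F^\epsilon).
\]
\item[(b)] If $\hat V_k$ is a positive multiple of $|k|^{-2}$, then
\[
\inf\sigma(H_N)=E_\FS+k_F^2E_\corr(w)+O(k_F^{1/2+\epsilon}).
\]
\end{enumerate}
\end{thm}

\begin{rmk}
Part (a) has the hypotheses of \cite[Theorem 1.3]{CHN1} and lowers the exponent $1-\frac1{94}$ there to $0$. Part (b) lowers the exponent $\frac56$ of \cite{CHN3} to $\frac12$ for the Coulomb potential. In both parts the lower bound is new and the upper bound is quoted from \cite{CHN2}. Both bounds in Theorem \ref{thm:main} are proved here.
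\end{rmk}

\begin{rmk}
The exponent $\theta$ is not optimal, and we do not track its value. The expected remainder in the thermodynamic limit is of order $r_s\log r_s$ \cite{CM}. We work with periodic boundary conditions throughout and do not compare them with those of \cite{LN}. We also do not address the results of \cite{CHN1} on excitations.
\end{rmk}

\subsection{Proof Strategy}

\subsubsection*{Lower Bound}
We write $\cH-E_\bos$ as a sum of squares of operators that are at most cubic in the fermions, plus a remainder. Such a factorization, with the terms $D_k$ inside the squares, was introduced in \cite{CHN3}, following \cite{Br}. It uses the positivity of anticommutators of odd operators, an idea that goes back to Bell \cite{Be}; see also \cite{Ch,GHNS}. Our version uses only the fields $b_{k,p}+b_{-k,-p}^*$ and $D_k$, which makes the algebra short.

The main new point is an estimate of the remainder that is uniform in the volume. Each term of the remainder has two momentum transfers $k$ and $l$. We write the RPA kernel as a superposition of product functions, fix $k$, and sum over $l$ by Parseval's identity. The sum over $k$ then produces a small factor $\alpha$ and no extra power of the volume. Related position-space estimates are used for the dilute Fermi gas in \cite{FGHP,GHNS}.

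\subsubsection*{Upper Bound}
We first work on a torus slightly larger than the screening length $\alpha^{-1/2}$. There we use a truncated ring coupled-cluster state, whose relation to the RPA is known in physics \cite{Fr}. It has few excitations, so crude estimates suffice. We then place independent copies of the \emph{excitations} of this state into one Fermi sea on the large torus, using localization in Fock space as in \cite{Le}. The Fermi sea itself is never localized, so there is no kinetic localization cost.

\medskip
\textbf{Outline of the Paper.} Section \ref{sec:prelim} contains two preliminary results. The lower bound is proved in Sections \ref{sec:fact} and \ref{sec:coul}, and the upper bound in Sections \ref{sec:small} and \ref{sec:glue}. The theorems are concluded in Section \ref{sec:concl}. Lattice estimates and Riemann sums are collected in the Appendix.

\medskip
\textbf{Notation.} Constants $c,C>0$ may depend on $\spin$ but not on $\alpha$ or $k_F$. We write $X\lesssim Y$ if $X\le C_\epsilon\alpha^{-\epsilon}Y$ for every $\epsilon>0$, and $\langle\cdot\rangle$ for the expectation in a normalized vector $\Psi$. We fix a radial Schwartz function $\omega\ge0$ on $\mathbb R^3$ with $\int\omega=1$ whose Fourier transform $\hat\omega$ is non-negative and supported in the unit ball.

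\section{One-Body Operators and Bilinear Estimates}\label{sec:prelim}

Let $\lambda$ be a positive diagonal matrix with entries $\lambda_p$, let $\one$ be the vector with all entries $1$, and let $w\ge0$ be a number. Put $P=w|\one\rangle\langle\one|$, $\Pi(t)=2w\sum_p\lambda_p/(\lambda_p^2+t^2)$ and $\hat w=w/(1+\Pi(0))$. Define
\begin{equation}\label{eq:Z}
Z(p,q)=\frac2\pi\int_0^\infty\frac w{1+\Pi(t)}\frac{t^2\,dt}{(\lambda_p^2+t^2)(\lambda_q^2+t^2)},\qquad
\eta(p)=\frac2\pi\int_0^\infty\frac w{1+\Pi(t)}\frac{dt}{\lambda_p^2+t^2}.
\end{equation}
The matrix $Z\ge0$ is such that $1+2Z$ is the operator $e^{-2K}$ of \cite[Theorem 3.1, Propositions 7.6 and 7.7]{CHN1}. Those results state that
\begin{equation}\label{eq:ric}
(1+2Z)\lambda(1+2Z)=\lambda+2P,\qquad \tr(\lambda Z)-\tfrac12\tr P=\frac1{2\pi}\int_0^\infty F(\Pi(t))\,dt .
\end{equation}

\begin{prop}\label{prop:onebody}
The following hold.
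\begin{enumerate}
\item[(a)] $\hat w\le(\lambda_p+\lambda_q)Z(p,q)\le w$.
\item[(b)] $(1+2Z)\lambda\eta=w\one$ and $\langle\eta,\lambda\eta\rangle=\frac12(w-\hat w)$.
\item[(c)] Let $T=Z(1+Z)^{-1}$ and $u=(1-T)\one$. Then $0<u(p)\le1$ and
\[
T(p,q)=\frac{w\,u(p)u(q)}{\lambda_p+\lambda_q},\qquad \|T\|\le\frac{\Pi(0)}{4+\Pi(0)},\qquad -\frac12\tr(PT)=\frac1{2\pi}\int_0^\infty F(\Pi(t))\,dt .
\]
\end{enumerate}
\end{prop}

\pf Part (a) follows from $0\le\Pi(t)\le\Pi(0)$ and $\frac2\pi\int_0^\infty\frac{t^2dt}{(x^2+t^2)(y^2+t^2)}=\frac1{x+y}$.

For (b), the identity $2w\sum_q\frac{t^2}{\lambda_q(\lambda_q^2+t^2)}=\Pi(0)-\Pi(t)$ gives $\eta=\hat w(1+2Z)\lambda^{-1}\one$. Thus $(1+2Z)\lambda\eta=\hat w(\lambda+2P)\lambda^{-1}\one=w\one$. It follows that $\langle\eta,\lambda\eta\rangle=\hat ww\langle\one,\lambda^{-1}\one\rangle=\frac12(w-\hat w)$.

For (c), we have $1+2Z=(1+T)(1-T)^{-1}$, so \eqref{eq:ric} becomes
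\[
\lambda T+T\lambda=(1-T)P(1-T).
\]
This is the formula for $T(p,q)$. Multiplying by $(1-T)^{-1}$ and taking the trace gives $2\tr(\lambda Z)=\tr P-\tr(PT)$, hence the trace formula. Summing $T(p,q)$ over $q$ gives
\[
u(p)\Big(1+w\sum_q\frac{u(q)}{\lambda_p+\lambda_q}\Big)=1 .
\]
So $u(p)$ never vanishes. It is continuous in $w$ and equals $1$ at $w=0$, hence it is positive, and then it is at most $1$. Finally $\|Z\|\le\tr Z\le\Pi(0)/4$ by (a).\eop

When $(\lambda,w)=((\lambda_{k,p})_{p\in L_k},w_k)$ we write $Z_k,\eta_k,T_k,u_k,\hat w_k$. These objects are invariant under $(k,p,q)\mapsto(-k,-p,-q)$.

\begin{prop}\label{prop:pars}
Let $\phi,\psi$ be finitely supported functions of the modes with $|\psi|\le1$.
\begin{enumerate}
\item[(a)] Let $Y_l=\sum_j\phi(j)\psi(j-l)a_j^\sharp a_{j-l}$, where $a^\sharp$ is $a$ or $a^*$. Then $\sum_{l\in\Lambda}\|Y_l\Psi\|^2\le\|\phi\|_2^2\langle\cN\rangle$.
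\item[(b)] Suppose also that $|\phi|\le1$ and that both supports have at most $n$ elements. Let $Y_l=\sum_j\phi(j)\psi(j-l)\no{c_{j-l}^*c_j}$, and suppose this sum has at most $r_l$ non-zero terms. Then for weights $0\le v_l\le v$,
\[
\sum_lv_l\|Y_l\Psi\|^2\le Cvn\langle\cN\rangle+C\sum_lv_lr_l .
\]
\end{enumerate}
\end{prop}

\pf (a) The Fourier series $\sum_le^{\ii l\cdot x}Y_l$ is the sum over spin labels of
\[
\Big(\sum_j\phi(j)e^{\ii j\cdot x}a_j^\sharp\Big)\Big(\sum_{j'}\psi(j')e^{-\ii j'\cdot x}a_{j'}\Big),
\]
with $j,j'$ of the given spin. By the canonical anticommutation relations, the norm of the first factor is the $\ell^2$-norm of its coefficients. Apply the Cauchy--Schwarz inequality in the spin label, average over $x$, and use Parseval's identity on both sides.

(b) Split $Y_l$ according to the sides of the Fermi sphere on which $j$ and $j-l$ lie. Three of the four parts have an operator $a$ on the right and are covered by (a). The fourth part $Y_l^+$ creates a pair and satisfies $[Y_l^{+*},Y_l^+]\le r_l$. Hence $\|Y_l^+\Psi\|^2\le\|Y_l^{+*}\Psi\|^2+r_l$, and (a) applies to $Y_l^{+*}$.\eop

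\section{Factorization of the Hamiltonian}\label{sec:fact}

Let $0<\alpha<\frac12$, and let $w\ge0$ be any even function supported in $0<|k|\le\alpha^{-1}$. We introduce a small gap:
\[
\delta=\alpha^2,\qquad e_j=\big||j|^2-1\big|+\delta .
\]
In this section $\lambda_{k,p}$ stands for $e_p+e_{p-k}$, and $Z_k,\eta_k,\hat w_k$ are defined with these shifted energies. We write $E_\bos^\delta,E_\ex^\delta$ for \eqref{eq:Ecorr} with the shifted energies and keep $E_\bos,E_\ex$ for the unshifted quantities. Define
\begin{gather*}
m_1=\sum_kw_k\|\lambda_k^{-1}\|_2,\qquad \|\lambda_k^{-1}\|_2^2=\sum_{p\in L_k}\lambda_{k,p}^{-2},\\
m_2^2=\sum_{\kappa}\nu(\kappa+\kappa^3)\max_{\kappa/2<|k|\le\kappa}w_k^2,\qquad m_3^2=\sum_kw_k^2|L_k|,
\end{gather*}
where $\kappa$ runs over $k_F^{-1},2k_F^{-1},4k_F^{-1},\dots$. Note that $\|w\|_2\le Cm_2$. The aim of this section is the following bound.

\begin{prop}\label{prop:general}
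For every normalized $N$-particle vector $\Psi$ in the form domain of $H_0$,
\begin{align*}
\langle H_0+W(w)\rangle\ge{}&E_\bos(w)+E_\ex^\delta(\hat w)+\frac12\sum_k\hat w_k\langle D_k^*D_k\rangle\\
&-\frac12\sum_kw_k\sum_{p\in L_k}\langle n_p+n_{p-k}\rangle-\delta\langle\cN\rangle-C(\log\alpha)^4\,\mathcal E,
\end{align*}
where
\[
\mathcal E=m_1\langle\cN\rangle^{1/2}\Big(m_2^2\langle\cN\rangle+m_3^2+\sum_kw_k^2\langle D_k^*D_k\rangle\Big)^{1/2}.
\]
\end{prop}

\subsection{An Exact Identity}

For a family $\beta=(\beta_{k,p})_{p\in L_k}$ of even operators, let
\[
d_p(\beta)=\sum_{k:\,p\in L_k}a_{p-k}^*\beta_{k,p},\qquad d_h(\beta)=-\sum_{k:\,h+k\in L_k}a_{h+k}^*\beta_{k,h+k}.
\]
Then $\sum_je_ja_j^*d_j(\beta)=\sum_{k,p}\lambda_{k,p}b_{k,p}^*\beta_{k,p}$. For two families, define the remainder
\[
\cR(\beta',\beta)=\sum_je_j\{d_j(\beta')^*,d_j(\beta)\}-\sum_{k,p}\lambda_{k,p}\beta_{k,p}'^*\beta_{k,p}.
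\]
It is sesquilinear, and $\cR(\beta',\beta)^*=\cR(\beta,\beta')$. Our choice of family is
\begin{equation}\label{eq:beta}
\beta_{k,p}=\sum_{q\in L_k}Z_k(p,q)\varphi_{k,q}+\eta_k(p)D_k,\qquad \varphi_{k,q}=b_{k,q}+b_{-k,-q}^* .
\end{equation}

\begin{prop}\label{prop:identity}
With $\beta$ as in \eqref{eq:beta} and $d_j=d_j(\beta)$,
\begin{align*}
H_0+\delta\cN+W(w)={}&\sum_je_j\big((a_j+d_j)^*(a_j+d_j)+d_jd_j^*\big)+E_\bos^\delta(w)+\frac12\sum_k\hat w_kD_k^*D_k\\
&-\sum_{k,p}\lambda_{k,p}Z_k(p,p)(n_p+n_{p-k})-\cR(\beta,\beta).
\end{align*}
\end{prop}

\pf By the definitions, the first sum on the right-hand side equals
\[
H_0+\delta\cN+\sum_{k,p}\lambda_{k,p}\big(b_{k,p}^*\beta_{k,p}+\beta_{k,p}^*b_{k,p}+\beta_{k,p}^*\beta_{k,p}\big)+\cR(\beta,\beta).
\]
Write $b_{k,p}=\frac12(\varphi_{k,p}+\pi_{k,p})$ with $\pi_{k,p}=b_{k,p}-b_{-k,-p}^*$. By \eqref{eq:ric}, $\frac12(\lambda Z+Z\lambda)+Z\lambda Z=\frac12P$. Together with Proposition \ref{prop:onebody}(b) and $\rho_k=\sum_p\varphi_{k,p}+D_k$, this gives
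\[
\sum_p\lambda_{k,p}\big(\tfrac12\varphi_{k,p}^*\beta_{k,p}+\tfrac12\beta_{k,p}^*\varphi_{k,p}+\beta_{k,p}^*\beta_{k,p}\big)=\tfrac12w_k\rho_k^*\rho_k-\tfrac12\hat w_kD_k^*D_k .
\]
Since $\beta_{k,p}^*=\beta_{-k,-p}$ and $\pi_{k,p}^*=-\pi_{-k,-p}$, the terms containing $\pi$ add up to
\[
\frac12\sum_{k,p}\lambda_{k,p}[\pi_{k,p}^*,\beta_{k,p}]=-\sum_{k,p}\lambda_{k,p}Z_k(p,p)(1-n_p-n_{p-k}).
\]
Here we used $[b_{k,p},b_{k,q}^*]=\delta_{p,q}(1-n_p-n_{p-k})$ and $[b_{k,p}^*,D_k]=[b_{-k,-p},D_k]=0$. The constant term is identified by \eqref{eq:ric}.\eop

\subsection{Analysis of the Remainder}

For $\tau\in\mathbb R$ let
\[
\varphi_k(\tau)=\sum_{q\in L_k}e^{\ii\tau\lambda_{k,q}}\varphi_{k,q}=\sum_je^{\ii\tau e_j}e^{\ii\tau e_{j-k}}c_{j-k}^*c_j,
\]
where the last sum is over those $j$ for which $j$ and $j-k$ lie on opposite sides of the Fermi sphere. We call a family \emph{elementary} if
\[
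\beta_{k,p}=v_k\,f_+(p)f_-(p-k)\,\sigma_k
\]
with the following properties.
\begin{itemize}
\item $|v_k|\le w_k$.
\item $|f_+(p)f_-(h)|\le(e_p+e_h)^{-1}$ for all particles $p$ and holes $h$.
\item Either $\sigma_k=\rho_k$ for all $k$, or $\sigma_k=\varphi_k(\tau)$ for all $k$, with $\tau$ independent of $k$.
\end{itemize}

\begin{lem}\label{lem:dec}
The family \eqref{eq:beta} is an integral of elementary families with respect to a measure of total variation at most $C(\log\alpha)^2$.
\end{lem}

\pf By \eqref{eq:Z} and $\frac{t^2}{\lambda^2+t^2}=\frac12\int_{\mathbb R}e^{-|\tau|}e^{\ii\tau\lambda/t}d\tau$,
\[
\beta_{k,p}=\frac2\pi\int_0^\infty\frac{w_k}{1+\Pi_k(t)}\,\frac1{\lambda_{k,p}^2+t^2}\Big(\rho_k-\varphi_k(0)+\frac12\int_{\mathbb R}e^{-|\tau|}\varphi_k(\tau/t)\,d\tau\Big)dt .
\]
It remains to decompose $(\lambda^2+t^2)^{-1}$, where $\lambda=e_p+e_h$. Only particles with $|p|\le1+\alpha^{-1}$ occur, so we set $f_+=0$ for the others. Then $2\delta\le\lambda\le\bar\lambda:=5\alpha^{-2}$. Every exponential of $\lambda$ is a product function of $p$ and $h$.

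For $t\ge\bar\lambda$ we use
\[
\frac1{\lambda^2+t^2}=\frac{\bar\lambda}{2t^2}\int_{\mathbb R}e^{-|\tau|}\,\frac{e^{\ii\tau\lambda/t}}{\bar\lambda}\,d\tau .
\]
The last fraction has modulus at most $1/\lambda$, and the total mass is $\int_{\bar\lambda}^\infty\bar\lambda t^{-2}dt=1$.

For $t<\bar\lambda$ we use
\[
\frac1{\lambda^2+t^2}=\int_0^\infty\frac{\sin(tr)}t\,c(r)\,\frac{e^{-r\lambda}}{c(r)}\,dr,\qquad c(r)=\min\{\bar\lambda,r^{-1}\}\,e^{-\delta r}.
\]
Again $e^{-r\lambda}/c(r)\le1/\lambda$. The total mass is at most $\int_0^\infty c(r)\int_0^{\bar\lambda}\min\{r,t^{-1}\}\,dt\,dr\le C(\log\alpha)^2$.\eop

\begin{prop}\label{prop:rem}
For elementary families $\beta,\beta'$ we have
$|\langle\cR(\beta',\beta)\rangle-\langle\Omega,\cR(\beta',\beta)\Omega\rangle|\le C\mathcal E$.
\end{prop}

\pf We estimate the contribution of the $d_p$. That of the $d_h$ is estimated in the same way, with particles and holes interchanged.

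\medskip
\emph{Step 1: The four terms.} Put $x=\beta_{k,p}$ and $y=\beta_{l,p}'^*$. Recall that $a_{p-k}^*=c_{p-k}$ and $a_{p-l}=c_{p-l}^*$. The anticommutation relations show that the contribution to $\cR(\beta',\beta)$ is
\begin{equation}\label{eq:four}
\sum_{k,l}\sum_{p\in L_k\cap L_l}e_p\Big(c_{p-k}[x,y]c_{p-l}^*+y\,c_{p-k}[x,c_{p-l}^*]+[c_{p-k},y]c_{p-l}^*\,x+[c_{p-k},y][x,c_{p-l}^*]\Big).
\end{equation}
Write $\sigma_k=\sum_js_k(j)c_{j-k}^*c_j$, so that $|s_k|\le1$ and $s_k(j)=s_k(k-j)$. For $p\in L_k\cap L_l$ let
\[
z_{kl}(p)=e_pf_+(p)f_-(p-k)\overline{f_+'(p)f_-'(p-l)},
\]
and let $z_{kl}(p)=0$ otherwise. Moving a constant between $f'_+$ and $f'_-$, we may assume $e_p|f_+'(p)|\le1$ and $|f_-'|\le1$. We extend $f'_-$ by zero outside the Fermi ball. Then
\begin{equation}\label{eq:zfac}
z_{kl}(p)=\phi_k(p-k)\overline{f'_-(p-l)},\qquad\|\phi_k\|_2\le\|\lambda_k^{-1}\|_2,
\end{equation}
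where $\phi_k$ does not depend on $l$. Also $|z_{kl}(p)|\le\min\{\lambda_{k,p}^{-1},\lambda_{l,p}^{-1}\}$.

\medskip
\emph{Step 2: Two auxiliary bounds.} If $j$ stands for one of $p-k$, $p-l$, $p-k-l$, then
\begin{equation}\label{eq:diag}
\sum_{k,l,p}w_kw_l|z_{kl}(p)|\,n_j\le m_1\|w\|_2\,\cN\le Cm_1m_2\,\cN .
\end{equation}
Indeed, in the last two cases fix $j$ and $k$. Then $l\mapsto p$ is injective, so the sum over $l$ is at most $\|w\|_2\|\lambda_k^{-1}\|_2$. The first case is symmetric.

Next, if $|l|\le\kappa$, then the coefficient of $\varphi_l(\tau)$ is a sum of two products $\phi(j)\psi(j-l)$. Here $|\phi|,|\psi|\le1$, both functions are supported in $\{||j|-1|\le\kappa\}$, and they do not depend on $l$. This shell contains at most $C\nu(\kappa+\kappa^3)$ modes. Applying Proposition \ref{prop:pars}(b) for each dyadic $\kappa$ gives
\begin{equation}\label{eq:fields}
\sum_lw_l^2\|\varphi_l(\tau)\Psi\|^2\le C\big(m_2^2\langle\cN\rangle+m_3^2\big).
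\end{equation}
Since $\rho_l=\varphi_l(0)+D_l$ and $\varphi_l(\tau)^*=\varphi_{-l}(-\tau)$, we conclude that
\begin{equation}\label{eq:fields2}
m_1\langle\cN\rangle^{1/2}\Big(\sum_lw_l^2\big(\|\sigma_l'\Psi\|^2+\|\sigma_l'^*\Psi\|^2\big)\Big)^{1/2}\le C\mathcal E .
\end{equation}

\emph{Step 3: The fourth term.} The operator $[c_{p-k},\sigma_l'^*][\sigma_k,c_{p-l}^*]$ is $c_{p-k-l}c_{p-k-l}^*$ times a coefficient of modulus at most $1$. After subtraction of its expectation in $\Omega$, the fourth term of \eqref{eq:four} is bounded by \eqref{eq:diag}.

\medskip
\emph{Step 4: The second and third terms.} The second term is $\sum_{k,l}v_k\overline{v_l'}\,\sigma_l'^*X_{kl}$, where
\[
X_{kl}=\sum_pz_{kl}(p)s_k(p-l)c_{p-k}c_{p-k-l}^*=\sum_h\phi_k(h)\psi_k(h-l)\,a_h^*c_{h-l}^*
\]
and $\psi_k(j)=\overline{f_-'(j+k)}s_k(j+k)$. Write $X_{kl}=X_{kl}^0+X_{kl}^+$ according to whether $h-l$ is a hole or a particle. By Proposition \ref{prop:pars}(a) and \eqref{eq:zfac}, for each fixed $k$,
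\[
\sum_l\big(\|X_{kl}^0\Psi\|^2+\|X_{kl}^{+*}\Psi\|^2\big)\le2\|\lambda_k^{-1}\|_2^2\langle\cN\rangle .
\]
We now write
\[
\sigma_l'^*X_{kl}=\sigma_l'^*X_{kl}^0+X_{kl}^+\sigma_l'^*+[\sigma_l'^*,X_{kl}^+].
\]
The first two operators have zero expectation in $\Omega$. By the Cauchy--Schwarz inequality in $l$ and \eqref{eq:fields2}, they contribute at most $C\mathcal E$. The commutator is a sum over $p$ of the operators $c_{p-k}^*c_{p-k}-c_{p-k-l}^*c_{p-k-l}$, with coefficients of modulus at most $|z_{kl}(p)|$. After subtraction of its expectation in $\Omega$, it is bounded by \eqref{eq:diag}.

The third term of \eqref{eq:four} is the adjoint of the second with $\beta$ and $\beta'$ interchanged.

\medskip
\emph{Step 5: The first term.} This term has zero expectation in $\Omega$. Let $\Sigma_{kl}=[\sigma_k,\sigma_l'^*]$. If $\sigma=\sigma'=\rho$, then $\Sigma_{kl}=0$. Otherwise we may assume $\sigma'_l=\varphi_l(\tau)$, after taking the adjoint if necessary.

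The operator $\Sigma_{kl}$ has zero expectation in $\Omega$. For $k\ne l$ this is momentum conservation, and for $k=l$ it follows from the symmetry $j\mapsto k-j$. Therefore
\[
\Sigma_{kl}^*=\sum_j\Big(s_l'(j+k)\overline{s_k(j+k)}-s_l'(j)\overline{s_k(j+k-l)}\Big)\no{c_{j+k-l}^*c_j}.
\]
Fix $k$ and let $|l|\le\kappa$. The coefficient is then a sum of four products $\phi(j)\psi(j+k-l)$ with $|\phi|,|\psi|\le1$, each factor being supported in a translate of $\{||j|-1|\le\kappa\}$. Each product is non-zero for at most $|L_l|$ values of $j$. As in \eqref{eq:fields},
\[
\sum_lw_l^2\|\Sigma_{kl}^*\Psi\|^2\le C\big(m_2^2\langle\cN\rangle+m_3^2\big)\qquad\text{for every }k.
\]
Moreover, $c_{p-k}\Sigma_{kl}c_{p-l}^*$ equals $\Sigma_{kl}a_{p-k}^*a_{p-l}$ plus a multiple of $n_{p-l}$ with coefficient of modulus at most $2$. The latter part is bounded by \eqref{eq:diag}. For the former part, \eqref{eq:zfac} and Proposition \ref{prop:pars}(a) give
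\[
\sum_l\Big\|\sum_pz_{kl}(p)a_{p-k}^*a_{p-l}\Psi\Big\|^2\le\|\lambda_k^{-1}\|_2^2\langle\cN\rangle .
\]
The Cauchy--Schwarz inequality in $l$, followed by summation over $k$, gives the bound $C\mathcal E$.\eop

\noindent\textbf{Proof of Proposition \ref{prop:general}:} We drop the sum of squares in Proposition \ref{prop:identity} and use $\lambda_{k,p}Z_k(p,p)\le w_k/2$. By Lemma \ref{lem:dec} and Proposition \ref{prop:rem}, we may replace $\cR(\beta,\beta)$ by its expectation in $\Omega$ at the cost of $C(\log\alpha)^4\mathcal E$.

We have $d_j^*\Omega=0$ and $\beta_{k,p}\Omega=\sum_qZ_k(p,q)b_{-k,-q}^*\Omega$. The norm $\|d_j\Omega\|^2$ is thus the sum of a direct and an exchange contraction, and the direct one cancels in $\cR$. With $l=p+q-k$,
\[
-\langle\Omega,\cR(\beta,\beta)\Omega\rangle=\sum_k{\sum_{p,q\in L_k}}'\lambda_{k,p}Z_k(p,q)Z_l(p,q)\ge E_\ex^\delta(\hat w).
\]
The inequality follows by symmetrizing in $p,q$, using $\lambda_{l,p}+\lambda_{l,q}=\lambda_{k,p}+\lambda_{k,q}$ and Proposition \ref{prop:onebody}(a).

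Finally, as a function of $t\in\mathbb R$, the shifted $\Pi_k$ is the convolution of the unshifted one with a Cauchy probability density. Since $F$ is concave, Jensen's inequality gives $E_\bos^\delta(w)\ge E_\bos(w)$.\eop

\section{Lower Bound for the Coulomb Potential}\label{sec:coul}

\begin{prop}\label{prop:lower}
Fix $C_1\ge1$. If $\alpha$ is small and $k_F^2\alpha\ge C_1^{-1}$, then
\begin{equation}\label{eq:lower}
\inf\sigma\big(H_0+W(w^C)\big)\ge E_\corr(w^C)-\mu\,\alpha^2\nu
\end{equation}
with $\mu\lesssim\alpha^{1/7}$. If also $k_F^2\alpha\le C_1$, then \eqref{eq:lower} holds with $\mu\lesssim\alpha^{1/4}$.
\end{prop}

\pf Let $\kappa_0=\alpha^{4/7}$ in the first case and $\kappa_0=0$ in the second. Put $\kappa_*=\max\{\kappa_0,k_F^{-1}\}\le C\alpha^{1/2}$ and $\kappa_1=\alpha^{1/3}$. For $k\in\Lambda_*$ define
\[
w_k=\frac{\alpha\,\hat\omega(\alpha k)}{\nu(|k|^2+\kappa_0^2)},\qquad w_k^>=\frac{\alpha\,\hat\omega(\alpha k)}{\nu(|k|^2+\kappa_1^2)} .
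\]

\emph{Step 1: Regularization.} Let $U_k=w_k^C(1-\hat\omega(\alpha k))$. Its continuous extension to $k=0$ satisfies $U_0\le C\alpha^3/\nu$. By Newton's theorem and Poisson summation, $\sum_{k\in\Lambda}U_ke^{\ii k\cdot x}\ge0$. Since $|L_k|\le N$, it follows that $W(U)\ge-\frac12N^2U_0\ge-C\alpha^3\nu$.

The remaining part $w^C-U-w$ is non-negative and at most $\alpha\kappa_0^2/(\nu|k|^2(|k|^2+\kappa_0^2))$. For it we use $\rho_k^*\rho_k\ge0$ and \eqref{eq:lune}. Altogether
\begin{equation}\label{eq:reg}
W(w)-W(w^C)\lesssim(\alpha^3+\alpha\kappa_0^2)\nu .
\end{equation}
We apply Proposition \ref{prop:general} to $w$ and estimate its terms in turn.

\medskip
\emph{Step 2: The error $\mathcal E$.} We use the shifted energies. For $\kappa\le6$, Proposition \ref{prop:count}(a) and a dyadic decomposition of the energies give
\[
\sum_{|k|\le\kappa}\|\lambda_k^{-1}\|_2^2\le\sum_he_h^{-1}\sum_{p:\,|p-h|\le\kappa}e_p^{-1}\lesssim\nu^2\kappa .
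\]
Hence $\sum_{|k|\le\kappa}\|\lambda_k^{-1}\|_2\lesssim\nu^{3/2}\kappa^2$. For $|k|\ge3$ we have $\|\lambda_k^{-1}\|_2\le C\nu^{1/2}|k|^{-2}$. Summing over dyadic shells, and using $w_k\le C\alpha/(\nu(|k|^2+\kappa_*^2))$, we find
\[
m_1\lesssim\alpha\nu^{1/2},\qquad m_2^2\le C\alpha^2\nu^{-1}\kappa_*^{-3},\qquad m_3^2\lesssim\alpha^2 .
\]
By \eqref{eq:lune}, $\Pi_k(0)\le C\nu w_k$. Thus
\begin{equation}\label{eq:what}
\hat w_k\ge\frac{\alpha\,\hat\omega(\alpha k)}{\nu(|k|^2+C\alpha)},\qquad
\hat w_k-w_k^>\ge\frac{c\,\alpha\,\hat\omega(\alpha k)\,\kappa_1^2}{\nu(|k|^2+\alpha)(|k|^2+\kappa_1^2)}\ge\frac{c\,\nu\kappa_*^4}{\alpha^2}\,w_k^2 .
\end{equation}
By Young's inequality we obtain
\begin{equation}\label{eq:Ebound}
C(\log\alpha)^4\mathcal E-\frac12\sum_k(\hat w_k-w_k^>)\langle D_k^*D_k\rangle\lesssim\big(\alpha^2\kappa_*^{-3/2}+\alpha^4\kappa_*^{-4}+\alpha^{3/2}\big)\langle\cN\rangle+\alpha^{5/2}\nu .
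\end{equation}

\emph{Step 3: The one-body terms.} The term $\frac12\sum_kw_k^>D_k^*D_k$ has not been used yet. We normal order it and combine the contraction with the one-body term of Proposition \ref{prop:general}. Let $S(j)=\sum_{h\in\Lambda,\,|h|\le1}w_{j-h}$, with $w_0=0$. Then
\begin{align*}
&\frac12\sum_kw_k^>\big(D_k^*D_k-\no{D_k^*D_k}\big)-\frac12\sum_kw_k\sum_{p\in L_k}(n_p+n_{p-k})\\
&\qquad\ge\sum_p\big(\tfrac12\|w\|_1-S(p)\big)n_p+\sum_h\big(S(h)-\tfrac12\|w\|_1\big)n_h-\tfrac12\|w-w^>\|_1\,\cN .
\end{align*}
The terms with $\|w\|_1$ cancel because $\sum_pn_p=\sum_hn_h$, and $\|w-w^>\|_1\le C\alpha\kappa_1$.

Let $S_\infty(j)=\alpha\int_{|h|\le1}|j-h|^{-2}dh$. Replacing $w$ by $w^C$ changes $S$ by at most $C\alpha(\kappa_0+\alpha^2)$. Comparing the sum with the integral cell by cell costs $C\alpha k_F^{-1}\log k_F$. Hence $|S-S_\infty|\lesssim\alpha^{3/2}$. The function $S_\infty$ is radially decreasing, being a convolution of two such functions, so $S_\infty(h)\ge S_\infty(p)$ for all $h,p$. Using $\sum_pn_p=\sum_hn_h$ again, we conclude that the right-hand side above is at least $-C\alpha^{4/3}\cN$.

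\medskip
\emph{Step 4: The normal-ordered term.} Define $w^>_0$ by the same formula as $w_k^>$, and let $D_0=\sum_pn_p-\sum_hn_h$. Then $\no{D_0^*D_0}=-\cN$ on the $N$-particle space, so including $k=0$ only lowers $\sum_kw_k^>\no{D_k^*D_k}$.

Let $L=2\pi k_F$. The function $V^>(x)=\sum_{k\in\Lambda}w_k^>e^{\ii k\cdot x}$ on the torus of side $L$ is non-negative, since it is the periodization of a mollified Yukawa potential. The operator $\frac12\sum_{k\in\Lambda}w_k^>\no{D_k^*D_k}$ is the pair interaction $V^>$ among the excitations, with a plus sign for particle-particle and hole-hole pairs and a minus sign for particle-hole pairs. We drop the positive part. With the fields
\[
a_+(x)=L^{-3/2}\sum_pe^{\ii p\cdot x}a_p,\qquad a_-(x)=L^{-3/2}\sum_he^{-\ii h\cdot x}a_h
\]
(one for each spin label), the expectation of the negative part is a sum of $\spin^2$ terms
\[
-\int V^>(z)\int\|a_-(x+z)a_+(x)\Psi\|^2dx\,dz .
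\]
Split the modes into $O(|\log\alpha|)$ classes $\{E/2<e_j\le E\}$, with dyadic $E\le2$, and the class $\{e_j>2\}$, which contains no holes. For each pair of classes, anticommute the field of lower energy $E$ to the left. By Proposition \ref{prop:count}(a), its squared norm is $\lesssim L^{-3}\nu E$. For the other field, the $x$-integral of the squared norm on $\Psi$ is at most $2E^{-1}\langle H_0+\delta\cN\rangle$. Since $\int V^>=L^3w_0^>$ and $\nu w_0^>=\alpha^{1/3}$,
\[
-\frac12\sum_{k\in\Lambda_*}w_k^>\langle\no{D_k^*D_k}\rangle\lesssim\alpha^{1/3}\langle H_0+\delta\cN\rangle .
\]

\emph{Step 5: The constants.} As $F$ is decreasing on $[0,\infty)$, $E_\bos(w)\ge E_\bos(w^C)$. The summand of $E_\ex$ is symmetric under $k\leftrightarrow l=p+q-k$, and $\sum_{q\in L_k}w^C_{p+q-k}\le C\alpha$. By \eqref{eq:lune} and \eqref{eq:what},
\[
E_\ex(w^C)-E_\ex(\hat w)\le C\alpha\sum_k(w_k^C-\hat w_k)\frac\nu{1+|k|^2}\le C\alpha^{5/2}\nu .
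\]
Using $2\hat w_k\hat w_l\le\hat w_k^2+\hat w_l^2$, the same symmetry, and the unshifted energies,
\[
E_\ex(\hat w)-E_\ex^\delta(\hat w)\le C\delta\sum_kw_k^2\Big(\sum_p\lambda_{k,p}^{-1}\Big)^2\le C\delta\alpha^2\kappa_*^{-1}\nu\le C\alpha^3\nu .
\]

\emph{Step 6: Conclusion.} By Proposition \ref{prop:count}(a), $\cN\lesssim\alpha\nu+\alpha^{-1}H_0$. Collecting Steps 1--5 gives
\begin{equation}\label{eq:oplower}
H_0+W(w^C)\ge E_\corr(w^C)-\mu_0(H_0+\alpha^2\nu),\qquad \mu_0\lesssim\frac\alpha{\kappa_*^{3/2}}+\frac{\alpha^3}{\kappa_*^4}+\alpha^{1/3}+\frac{\kappa_0^2}\alpha .
\end{equation}
Thus $\mu_0\lesssim\alpha^{1/7}$ in the first case and $\mu_0\lesssim\alpha^{1/4}$ in the second.

Choose $\mu_0\le\frac12$ of this size so that \eqref{eq:oplower} holds for all couplings in $[\alpha,2\alpha]$. Write
\[
H_0+W(w^C)=\mu_0H_0+(1-\mu_0)\Big(H_0+W\big(w^C/(1-\mu_0)\big)\Big)
\]
and apply \eqref{eq:oplower} to the bracket. The resulting multiple of $H_0$ is non-negative. Finally, $F(bx)\ge b^2F(x)$ for $b\ge1$, $E_\ex$ is quadratic and non-negative, and $|E_\bos(w^C)|\lesssim\alpha^2\nu$ by \eqref{eq:size}. This proves \eqref{eq:lower}.\eop

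\section{The Trial State on a Small Torus}\label{sec:small}

For a set $\cI$ of modes, let $E_\corr(w;\cI)$ denote \eqref{eq:Ecorr} with each lune restricted to those $p$ for which $p\in\cI$ and $p-k\in\cI$.

In this section only, we use unscaled units. Momenta lie in $\Z^3$, the Fermi radius is $R$, and $H_0=\sum_j||j|^2-R^2|\,n_j$.

\begin{prop}\label{prop:small}
There are $c,C>0$ such that the following holds whenever $R\ge C$ and $\log R\le\Theta\le R^c$. Let $\cI$ be a spin-independent set of modes with $\cI=-\cI$, on which $||j|-R|\ge1$ and $|j|\le\Theta R$. Let $w$ be an even function on $\Z^3$ with $0\le w_k\le\Theta R^{-1}(1+|k|^2)^{-1}$.

Then there is a normalized vector $\Psi$ with at most $\Theta^C$ excitations, all in $\cI$, with zero total momentum and equally many particles and holes of each spin, such that
\[
\Big\langle H_0+\frac12\sum_{k\in\Z^3}w_k\no{\rho_k^*\rho_k}\Big\rangle\le E_\corr(w;\cI)+\Theta^C .
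\]
\end{prop}

The operator is normal ordered, so only modes in $\cI$ contribute to its expectation. We therefore restrict all mode sums to $\cI$, and $w$ to $|k|\le2\Theta R$. We write $X\preceq Y$ for $X\le\Theta^CY$. By the assumptions and \eqref{eq:lune},
\[
\lambda_{k,p}\ge R,\qquad\sum_p\lambda_{k,p}^{-1}\le CR,\qquad|L_k|\le CR^2|k|,\qquad\|w\|_1\preceq1 .
\]
Let $T_k,u_k$ be as in Proposition \ref{prop:onebody}(c), and put
\[
y_k=T_k\one=\one-u_k,\qquad\xi_k(p)={\sum_{q\in L_k}}'T_{p+q-k}(p,q).
\]
Since $0\le T_k(p,q)\le w_k/(\lambda_{k,p}+\lambda_{k,q})$, we have $(T_k^2)(p,p)\le Cw_k^2$ and $\xi_k(p)\le\|w\|_1/\lambda_{k,p}$. In this way we obtain
\begin{equation}\label{eq:Tb}
\begin{gathered}
(1-\|T_k\|)^{-1}\preceq1,\qquad\sum_k\tr T_k^2\preceq1,\qquad\sum_k\max_{p,q}T_k(p,q)\preceq R^{-1},\\
\sum_k\max_p(T_k^2)(p,p)\preceq R^{-2},\qquad 0\le y_k(p)\preceq|k|^{-2},\qquad\|\xi_k\|_2\preceq1 .
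\end{gathered}
\end{equation}

\subsection{Construction of the State}

Define
\[
\mathcal T=\frac12\sum_k\sum_{p,q\in L_k}T_k(p,q)b_{k,p}^*b_{-k,-q}^*=\frac12\sum T(ph,p'h')\,a_p^*a_h^*a_{p'}^*a_{h'}^*,\qquad\Psi_n=\frac{(-\mathcal T)^n}{n!}\Omega .
\]
The operator $d_j=[a_j,\mathcal T]$ equals $d_j(\beta)$ for $\beta_{k,p}=\sum_qT_k(p,q)b_{-k,-q}^*$. It contains only creation operators, so it commutes with $\mathcal T$. Hence
\begin{equation}\label{eq:cc}
a_j\Psi_n=-d_j\Psi_{n-1}.
\end{equation}
We will also use
\begin{equation}\label{eq:ad}
\begin{aligned}
\{a_h,d_p\}&=\sum_{p',h'}\big(T(ph,p'h')-T(ph',p'h)\big)a_{p'}^*a_{h'}^*,\\
\{a_{p'},d_p\}&=-\sum_{h,h'}T(ph,p'h')\,a_h^*a_{h'}^* .
\end{aligned}
\end{equation}

\begin{lem}\label{lem:decay}
There is $n_0\preceq1$ such that $\Psi=\sum_{n\le n_0}\Psi_n$ satisfies $\|\Psi_{n_0}\|\le R^{-10}\|\Psi\|$.
\end{lem}

\pf Let $d$ be a homogeneous cubic polynomial in the $a_j^*$. Put $\partial_jd=\{a_j,d\}$ and $\partial_{jj'}d=[a_{j'},\partial_jd]$. Wick's theorem gives (compare \cite{Be,Ch})
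\[
\{d^*,d\}=\|d\Omega\|^2-\sum_{j<j'}(\partial_{jj'}d)(\partial_{jj'}d)^*+\sum_j(\partial_jd)(\partial_jd)^* .
\]
Let $\Phi=\Psi_{n-1}$, which has $r=2n-2$ particles and $r$ holes. By \eqref{eq:cc},
\[
2n\|\Psi_n\|^2=\sum_p\|d_p\Phi\|^2\le\sum_p\|d_p\Omega\|^2\|\Phi\|^2+\sum_{p,j}\|\{a_j,d_p\}^*\Phi\|^2 .
\]
Here $\sum_p\|d_p\Omega\|^2\preceq1$ by \eqref{eq:Tb}.

By the Schur test and \eqref{eq:Tb}, the kernel $T(ph',p'h)$ in the first line of \eqref{eq:ad} has norm $\preceq R^{-1}$ as a matrix from $(p',h')$ to $(p,h)$. The same holds for the kernel in the second line, as a matrix from $(h,h')$ to $(p,p')$. Up to an error $\preceq n^2R^{-1}\|\Phi\|^2$, the last sum is therefore
\[
\sum_k\sum_{p,q}(T_k^2)(p,q)\langle\Phi,b_{k,p}^*b_{k,q}\Phi\rangle=\Big\langle\Phi,\sum_{a,b=1}^r\hat T_{ab}^2\,\Phi\Big\rangle .
\]
Here $\hat T_{ab}$ is the momentum-conserving two-body operator $\bigoplus_kT_k$, acting on the $a$-th particle and the $b$-th hole.

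For fixed $a$, the operator $\sum_b\hat T_{ab}^2$ has the same norm as the block matrix $(\hat T_{ab}\hat T_{ab'})_{b,b'}$. This norm is at most $\|\hat T\|^2+r\|\hat T_{11}\hat T_{12}\|$. On each sector of fixed total momentum of one particle and two holes, the squared Hilbert--Schmidt norm of $\hat T_{11}\hat T_{12}$ is
\[
\sum_{p,h,h'}\hat T^2(ph,ph)\,\hat T^2(ph',ph')\le\spin\Big(\sum_k\max_p(T_k^2)(p,p)\Big)^2\preceq R^{-4},
\]
because in the sector $p-h$ and $p-h'$ determine the momentum of $p$. Hence, for some constant $C_2$,
\[
\|\Psi_n\|^2\le\Big(1-\Theta^{-C_2}+\Theta^{C_2}\Big(\frac1n+\frac nR\Big)\Big)\|\Psi_{n-1}\|^2 .
\]
The factor is at most $1-\frac12\Theta^{-C_2}$ for $4\Theta^{2C_2}\le n\le R/(4\Theta^{2C_2})$. Take $n_0=\lceil4\Theta^{2C_2}\rceil+\lceil40\,\Theta^{C_2}\log R\rceil$, which lies in this range if $c$ is small. The claim follows since the $\Psi_n$ are orthogonal.\eop

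\subsection{Computation of the Energy}

\noindent\textbf{Proof of Proposition \ref{prop:small}:} Take $\Psi$ from Lemma \ref{lem:decay}, and rescale all $\Psi_n$ by one constant so that $\|\Psi\|=1$. All vectors below have $\cN\preceq1$. On such vectors, the Cauchy--Schwarz inequality bounds a normal-ordered monomial of degree at most $4$ by $\Theta^C$ times the $\ell^2$-norm of its kernel. We use this repeatedly.

\medskip
\emph{Step 1: Non-bosonizable terms.} We have
\begin{align*}
\frac12\sum_kw_k\no{\rho_k^*\rho_k}={}&\sum_{k\ne0}w_k\big(B_k^*B_k+\tfrac12B_k^*B_{-k}^*+\tfrac12B_{-k}B_k\big)\\
&+2\,\mathrm{Re}\sum_{k\ne0}w_kB_k^*D_k+\frac12\sum_kw_k\no{D_k^*D_k}.
\end{align*}
For $|k|\le\kappa$, the holes in $B_k$ lie in a set of at most $CR^2\kappa$ modes. Proposition \ref{prop:pars}(a) and a dyadic decomposition give
\begin{equation}\label{eq:Bsum}
\sum_kw_k\|B_k\Psi\|\preceq\sum_\kappa(R^{-2}\kappa^{-1})^{1/2}(R^2\kappa)^{1/2}\preceq1 .
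\end{equation}
Also $\|D_k\Psi\|\le\|\cN\Psi\|$ and $|\langle\no{D_k^*D_k}\rangle|\le\langle\cN^2\rangle$. So the terms containing $D_k$ are $\preceq1$.

\medskip
\emph{Step 2: Bosonizable terms.} Write $b_k(f)=\sum_pf(p)b_{k,p}$, and identify $L_{-k}$ with $L_k$ by reflection. By \eqref{eq:cc}, $(a_j+d_j)\Psi=d_j\Psi_{n_0}$. All terms involving $\Psi_{n_0}$, here and below, are $\preceq R^4\|\Psi_{n_0}\|$ and can be neglected. Thus, up to such terms,
\[
\langle H_0\rangle=-\sum_{k,p,q}\lambda_{k,p}T_k(p,q)\langle b_{k,p}^*b_{-k,-q}^*\rangle=-\frac12\sum_kw_k\langle b_k^*(u_k)b_{-k}^*(u_k)\rangle,
\]
where we symmetrized in $p,q$ and used Proposition \ref{prop:onebody}(c). Let $\tilde B_k=B_k+b_{-k}^*(y_k)$. Inserting $u_k=\one-y_k$ and using the symmetry $k\mapsto-k$, we find
\begin{align}
&\sum_kw_k\big(B_k^*B_k+\tfrac12B_k^*B_{-k}^*+\tfrac12B_{-k}B_k-\tfrac12b_k^*(u_k)b_{-k}^*(u_k)\big)\nonumber\\
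&\qquad=\sum_kw_k\big(B_k^*+\tfrac12B_{-k}-\tfrac12b_k^*(y_k)\big)\tilde B_k-\frac12\sum_kw_k[B_{-k},b_{-k}^*(y_k)].\label{eq:alg}
\end{align}
The last term, including its sign, equals
\[
-\frac12\sum_kw_k\sum_py_k(p)(1-n_p-n_{p-k}).
\]
By Proposition \ref{prop:onebody}(c) and \eqref{eq:Tb}, its expectation is $E_\bos(w;\cI)$ up to an error $\preceq1$.

\medskip
\emph{Step 3: The exchange term.} By \eqref{eq:cc}, $b_{k,p}\Psi_n=(-\{a_{p-k},d_p\}+d_pa_{p-k})\Psi_{n-1}$. Summing over $p$ and using \eqref{eq:ad}, we get, up to a term involving $\Psi_{n_0}$,
\[
\tilde B_k\Psi=G_k\Psi,\qquad G_k=b_{-k}^*(\xi_k)+\sum_{p\in L_k}d_pa_{p-k}.
\]
By \eqref{eq:Tb}, both kernels in $G_k$ have $\ell^2$-norm $\preceq1$. Hence $\|G_k\Psi\|,\|G_k^*\Psi\|\preceq1$. Moreover,
\[
\sum_kw_k\|b_k(y_k)\Psi\|\preceq\sum_kw_k|k|^{-2}|L_k|^{1/2}\preceq\sum_k|k|^{-7/2}\preceq1 .
\]
Combine this with \eqref{eq:Bsum} and $B_{-k}G_k=G_kB_{-k}+[B_{-k},G_k]$. The expectation of the first sum on the right of \eqref{eq:alg} is then $\frac12\sum_kw_k\langle[B_{-k},G_k]\rangle$, up to an error $\preceq1$.

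We have $[B_{-k},b_{-k}^*(\xi_k)]=\sum_p\xi_k(p)(1-n_{-p}-n_{k-p})$. Its constant part contributes
\[
\frac12\sum_kw_k{\sum_{p,q}}'T_{p+q-k}(p,q)\le E_\ex(w;\cI),
\]
and the rest contributes $\preceq1$.

It remains to consider $\sum_p[B_{-k},d_p]a_{p-k}$. A single contraction with $B_{-k}$ replaces one creation operator of $d_p$ by an annihilation operator, through an injective shift of the mode. The single contractions therefore give normal-ordered quartic monomials whose kernels have $\ell^2$-norm $\preceq1$. The double contractions give $\sum_p(y_k(p)-\xi_k(p))n_{p-k}$, which is also $\preceq1$. Since $\|w\|_1\preceq1$, the proof is complete.\eop

\section{Extension of the Trial State to a Large Torus}\label{sec:glue}

We return to the scaled units. Let $e_\corr$ be the continuum version of $\nu^{-1}E_\corr(w^C)$, defined in Section \ref{sec:riemann}.

\begin{prop}\label{prop:upper}
There is $\theta_0>0$ such that for each $0<\theta\le\theta_0$ the following holds. If $\alpha$ is small, $M=\alpha^{-\theta}$ and $k_F\ge\alpha^{-1/2}M^4$, then
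\[
\inf\sigma\big(H_0+W(w^C)\big)\le\nu\big(e_\corr+C\alpha^2M^{-1}|\log\alpha|\big).
\]
\end{prop}

\pf Put
\[
m=\lfloor k_F\alpha^{1/2}M^{-4}\rfloor,\qquad R=k_F/m,\qquad\delta_1=\alpha^{1/2}M^{-3},\qquad\delta_2=\alpha^{1/2}M^{-1}.
\]
Then $1\le R\alpha^{1/2}M^{-4}\le2$. The torus $\mathbb T$ of side $2\pi k_F$ is the union of $m^3$ translates $Q+y$ of the cube $Q=[0,2\pi R)^3$. Let $\cI$ be the set of modes with momenta in $R^{-1}\Z^3\subset\Lambda$ such that $||j|-1|\ge\delta_2$ and $|j|\le M$.

\medskip
\emph{Step 1: The effective potential.} Let $\chi$ be the convolution on $\mathbb T$ of $1_Q$ with the periodization of $\delta_1^3\omega(\delta_1x)$, and let $\chi_y=\chi(\cdot-y)$. Then $0\le\chi\le1$ and $\sum_y\chi_y=1$. The Fourier coefficients of $\chi$ vanish for $|k|>\delta_1$. Moreover, $\|\chi-1_Q\|_1\le C|Q|/(R\delta_1)\le C|Q|/M$. Define
\[
\vartheta(k)=\frac1{|Q|}\int_{\mathbb T}\chi^2e^{-\ii k\cdot x}dx,\qquad\tilde w_k=\sum_{k'\in\Lambda_*}w_{k'}^C|\vartheta(k'-k)|^2\quad(k\in R^{-1}\Z^3).
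\]
We have $|\vartheta|\le1$, $\vartheta(k)=0$ for $|k|>2\delta_1$, and $\sum_{k\in\Lambda}|\vartheta(k)|^2=m^3|Q|^{-1}\int\chi^4=m^3(1+O(M^{-1}))$. Consequently
\begin{equation}\label{eq:wt}
\tilde w_k=\frac\alpha{R^3|k|^2}\Big(1+O\Big(\frac1M+\frac{\delta_1}{|k|}\Big)\Big)\quad(|k|\ge4\delta_1),\qquad\tilde w_k\le C\alpha\delta_1\quad(|k|\le4\delta_1).
\end{equation}
Multiply momenta by $R$ and energies by $R^2$. Then Proposition \ref{prop:small} applies to $\tilde w$ and $\cI$ with $\Theta=M^{12}$, provided $\theta_0$ is small. In scaled units it gives a vector $\Psi$ with at most $M^C$ excitations and
\begin{equation}\label{eq:smallE}
\Big\langle H_0+\frac12\sum_{k\in R^{-1}\Z^3}\tilde w_k\no{\rho_k^*\rho_k}\Big\rangle\le E_\corr(\tilde w;\cI)+M^CR^{-2}.
\end{equation}

\emph{Step 2: The state on $\mathbb T$.} Let $\mathfrak k$ be the span of the plane waves in $\cI$, viewed as periodic functions with the norm of $L^2(Q)$. Define
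\[
J:\bigoplus_y\mathfrak k\to L^2(\mathbb T;\mathbb C^\spin),\qquad J(f_y)_y=\sum_y\chi_yf_y .
\]
This is a contraction, because $|\sum_y\chi_yf_y|^2\le\sum_y\chi_y|f_y|^2$ and $\int_{\mathbb T}\chi_y|f_y|^2=\int_Q|f_y|^2$. It shifts momenta by at most $\delta_1\le\delta_2/2$, so it maps particles to particles and holes to holes. The isometry $f\mapsto(Jf,(1-J^*J)^{1/2}f)$ has the same property.

Let $\Psi^\otimes$ be the product of $m^3$ copies of $\Psi$. Apply the second quantization of this isometry to the excitations of $\Psi^\otimes$, and trace out the second component. The result is a density matrix $\Gamma$ on the Fock space over $L^2(\mathbb T;\mathbb C^\spin)$ with
\[
\tr\big(\Gamma\,\no{c^\sharp(f_1)\cdots c^\sharp(f_r)}\big)=\big\langle\Psi^\otimes,\no{c^\sharp(J^*f_1)\cdots c^\sharp(J^*f_r)}\Psi^\otimes\big\rangle .
\]
In other words, in normal-ordered expectations the field $c(x)$ is replaced by $\sum_y\chi_y(x)c^y(x)$, where $c^y$ is the field of the $y$-th copy. The state $\Gamma$ commutes with the particle number and has at most $m^3M^C$ excitations. All of them satisfy $||j|-1|\ge\delta_2/2$ and $|j|\le M+1$.

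\medskip
\emph{Step 3: Its energy.} The one-body density matrix of $\Psi$ is diagonal, and $\sum_j\langle\no{c_j^*c_j}\rangle=0$. Since $H_0=\sum_j(|j|^2-1)\no{c_j^*c_j}$,
\[
\tr(\Gamma H_0)=m^3\sum_j\langle\no{c_j^*c_j}\rangle\Big(\vartheta(0)(|j|^2-1)+\frac{\|\nabla\chi\|_2^2}{|Q|}\Big)=m^3\vartheta(0)\langle H_0\rangle\le m^3\langle H_0\rangle .
\]
Next consider $\frac12\sum_{k\in\Lambda_*}w_k^C\tr(\Gamma\no{\rho_k^*\rho_k})$. By momentum conservation, the terms in which all four fields belong to one copy give exactly
\[
\frac{m^3}2\sum_{k\in R^{-1}\Z^3}\tilde w_k\langle\no{\rho_k^*\rho_k}\rangle .
\]
Each copy has a fixed particle number, so any other non-zero term pairs a creation with an annihilation field in each of two copies $y\ne y'$. The direct pairing vanishes, because the normal-ordered density of $\Psi$ is zero. The exchange pairings are bounded by
\[
\sum_{y,y'}\sum_{j,j'}\langle n_j\rangle\langle n_{j'}\rangle\sum_{k\in\Lambda_*}w_k^C|\vartheta_{yy'}(k-j+j')|^2\le m^3M^C\alpha\delta_1 .
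\]
Here $\vartheta_{yy'}$ is defined like $\vartheta$ with $\chi_y\chi_{y'}$ in place of $\chi^2$. We used that it is supported in $|k|\le2\delta_1$ and that $\sum_{y'}|\vartheta_{yy'}|\le1$.

\medskip
\emph{Step 4: The particle number.} In each sector of $\Gamma$, the particle number differs from $N$ by an integer $z$ with $|z|\le m^3M^C$. Landau's estimate $|\{n\in\Z^3:|n|\le r\}|=\frac{4\pi}3r^3+O(r^{3/2})$ (see \cite{Kr}) shows that, on each side of the Fermi sphere, there are at least $k_F^3R^{-5/4}=m^3R^{7/4}$ modes with $||j|-1|\le R^{-5/4}$. These modes are not excited in $\Gamma$. We excite $|z|$ of them so as to restore the particle number $N$.

This raises $H_0$ by at most $3R^{-5/4}|z|$. As the term $k=0$ is absent, the normal-ordered interaction changes only by exchange terms. These are at most $C|z|\sum_{|k|\le M+3}w_k^C\le C\alpha M|z|$.

\medskip
\emph{Step 5: Conclusion.} On the $N$-particle space, Wick's theorem gives
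\[
W(w^C)=\frac12\sum_{k\in\Lambda_*}w_k^C\no{\rho_k^*\rho_k}-\sum_jS^C(j)\no{c_j^*c_j},\qquad0\le S^C(j)=\sum_{h\in\Lambda,\,|h|\le1,\,h\ne j}w_{j-h}^C\le C\alpha .
\]
Combining \eqref{eq:smallE} with Steps 3 and 4, and using $\alpha\le4M^8R^{-2}$, we obtain
\[
\inf\sigma\big(H_0+W(w^C)\big)\le m^3\big(E_\corr(\tilde w;\cI)+M^CR^{-5/4}\big)\le\nu\big(R^{-3}E_\corr(\tilde w;\cI)+M^C\alpha^{17/8}\big).
\]
For small $\theta_0$ we have $M^C\alpha^{1/8}\le M^{-1}$. The claim now follows from \eqref{eq:wt} and Proposition \ref{prop:riemann}.\eop

\section{Conclusion of the Main Results}\label{sec:concl}

\subsection{Proof of Theorem \ref{thm:main}}

We have $\alpha\sim r_s$, and the hypothesis on $N$ gives $k_F\ge c\,\alpha^{-1/2-\gamma/3}$. Let $M=\alpha^{-2\theta}$ with $2\theta\le\theta_0$ and $2\theta<\min\{\frac\gamma{12},\frac17\}$. Proposition \ref{prop:upper} gives an upper bound. Proposition \ref{prop:lower}, together with Proposition \ref{prop:riemann} for $R=k_F$, gives the matching lower bound. Thus
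\[
\inf\sigma(\cH)=\nu\big(e_\corr+O(\alpha^{2+\theta})\big).
\]
Now $\varepsilon_c=p_F^2\inf\sigma(\cH)/N$, where $p_F=(\pi^2\alpha)^{-1}$. Moreover,
\[
\frac N\nu=\frac{4\pi\spin}3\big(1+O(k_F^{-1})\big),\qquad2\pi\spin\alpha=\frac{2\spin r_s}{\pi c_F}\big(1+O(k_F^{-1})\big),\qquad k_F^{-1}\le\alpha^{1/2}.
\]
Inserting Proposition \ref{prop:expansion} and $\int_0^\infty I_0^2\,du=\frac\pi3(1-\log2)$, we obtain $\varepsilon_c=A\log r_s+B+O(r_s^\theta)$.\eop

\subsection{Proof of Theorem \ref{thm:mf}}

For $\spin=1$, $g=k_F^{-1}$ and $\sum_k\hat V_k^2<\infty$, \cite[Theorem 1.1]{CHN2} states that
\[
\inf\sigma(H_N)\le E_\FS+k_F^2E_\corr(w)+C\Big(\sum_k\hat V_k^2\min\{|k|,k_F\}\Big)^{1/2}.
\]
The last term is $O(1)$ in case (a) and $O(\sqrt{\log k_F})$ in case (b). In case (a), \eqref{eq:lune} also gives $k_F^2E_\ex(w)\le Ck_F^2\nu\|w\|_1^2\le Ck_F^{-1}$. This proves both upper bounds.

In case (b) we have $\alpha\sim k_F^{-2}$. The lower bound is the second part of Proposition \ref{prop:lower}, since $k_F^2\alpha^{9/4}\nu\sim k_F^{1/2}$.

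In case (a), set $\alpha=k_F^{-2}$ and let constants depend on $V$. We have $\|w\|_1\le Ck_F^{-3}$ and $\sum_k|k|w_k\le Ck_F^{-4}$. By $\rho_k^*\rho_k\ge0$, removing the terms $|k|>k_F$ from $W(w)$ costs at most $N\sum_{|k|>k_F}w_k\le Ck_F^{-2}$. It can only increase $E_\bos$. For the truncated potential, Proposition \ref{prop:count}(b), the bound $w_k\le Ck_F^{-4}|k|^{-1}$ and \eqref{eq:lune} give
\[
m_1\lesssim k_F^{-1},\qquad m_2+m_3\le Ck_F^{-2},\qquad w_k^2\le Ck_F^{-3}\hat w_k .
\]
In Proposition \ref{prop:general}, the part of $\mathcal E$ containing $D_k$ is absorbed by $\frac12\sum_k\hat w_k\langle D_k^*D_k\rangle$. The one-body term is at least $-\|w\|_1\langle\cN\rangle$, and $E_\ex^\delta(\hat w)\ge0$. Hence $E_\bos(w)-\cH\lesssim k_F^{-3}\cN+k_F^{-2}$, which is the stated operator inequality.

Finally, $\rho_k^*\rho_k\ge0$ and \eqref{eq:lune} give $\cH\ge H_0-Ck_F^{-1}$. A ground state has $\langle\cH\rangle\le0$, so $\langle\cN\rangle\le2k_F^2\langle H_0\rangle\le Ck_F$. The lower bound on the energy follows.\eop

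\appendix
\section{Appendix: Lattice Estimates and Riemann Sums}

\subsection{Lattice Points near the Fermi Sphere}

For the unshifted energies, and for large $k_F$ and all $k\in\Lambda_*$,
\begin{equation}\label{eq:lune}
|L_k|\le C\nu\min\{|k|,1\},\qquad\sum_{p\in L_k}\lambda_{k,p}^{-1}\le\frac{C\nu}{1+|k|^2}.
\end{equation}
For $|k|\le3$ these are \cite[Propositions A.1 and A.2]{CHN1}. For $|k|\ge3$ they follow from $\lambda_{k,p}\ge|k|^2/3$. We also need the following classical bound.

\begin{lem}\label{lem:circle}
For $k\in\Z^3\setminus\{0\}$ and integers $n\ge0$ and $n'$, there are at most $C_\epsilon(|k|(n+1))^\epsilon$ points $p\in\Z^3$ with $|p|^2=n$ and $k\cdot p=n'$.
\end{lem}

\pf We may assume $k_1^2+k_2^2\ne0$. The integers $X=|k|^2p_3-k_3n'$ and $Y=k_1p_2-k_2p_1$ determine $p$, and they satisfy
\[
X^2+|k|^2Y^2=(k_1^2+k_2^2)(|k|^2n-n'^2).
\]
For $D,r\ge1$, the equation $X^2+DY^2=r$ has at most $6d(r)$ solutions, where $d$ is the divisor function. Indeed, an imaginary quadratic field has at most $d(r)$ integral ideals of norm $r$ and at most $6$ units. The claim follows from $d(r)\le C_\epsilon r^\epsilon$.\eop

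\begin{prop}\label{prop:count}
\begin{enumerate}
\item[(a)] Let $e_j=||j|^2-1|+\delta$ with $\delta=\alpha^2$. For $\delta\le E\le100$, $\kappa\ge k_F^{-1}$ and any $j_0$,
\[
|\{j:e_j\le E,\ |j-j_0|\le\kappa\}|\lesssim\nu E\min\{\kappa,1\}.
\]
\item[(b)] For $0<|k|\le k_F$ we have $\sum_{p\in L_k}\lambda_{k,p}^{-2}\le C_\epsilon k_F^{4+\epsilon}$.
\end{enumerate}
\end{prop}

\pf (a) If $E\ge k_F^{-1}$, comparison with the volume of the lattice cells gives the bound $C\nu E\min\{\kappa,1\}^2$. Otherwise $k_F\le\alpha^{-2}$. Since $k_F^2\in\mathbb N+\frac12$, the points lie on at most $4Ek_F^2$ spheres and in at most $Ck_F\min\{\kappa,1\}$ lattice planes parallel to a coordinate plane. By Lemma \ref{lem:circle}, each intersection contains $\lesssim1$ points.

(b) In unscaled units, $\lambda_{k,p}$ is an integer $r$ with $1\le r\le Ck_F^4$. Its value determines $k\cdot p$, and it leaves at most $r$ values for $|p|^2\in(k_F^2,k_F^2+r]$. By Lemma \ref{lem:circle}, the unscaled sum is at most $C_\epsilon k_F^\epsilon\sum_r r^{-1}$. Scaling gives the factor $k_F^4$.\eop

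\subsection{Riemann Sums}\label{sec:riemann}

We consider lattices $R^{-1}\Z^3$ with Fermi radius $1$. Let $e_\corr=e_\bos+e_\ex$ be obtained from $R^{-3}E_\corr(w)$, with $w_k=\alpha R^{-3}|k|^{-2}$, by replacing each $R^{-3}\sum$ over momenta by an integral over $\mathbb R^3$. Below, $\int$ denotes either the integral or $R^{-3}\sum$, with $k=0$ omitted. The bounds \eqref{eq:lune} hold in the continuum as well.

We have $|F'(x)|\le\min\{1,x\}$ and $\frac1\pi\int_0^\infty\Pi_k\,dt=w_k|L_k|$. Also $\int1_{L_k}(q)|p+q-k|^{-2}dq\le C$. Hence, on the lattice and in the continuum, the bosonic and exchange energies divided by $R^3$ are bounded in modulus by
\begin{equation}\label{eq:size}
C\int\frac{\alpha\min\{|k|,1\}}{|k|^2}\min\Big\{1,\frac\alpha{|k|^2(1+|k|^2)}\Big\}dk\le C\alpha^2|\log\alpha|\qquad\text{and}\qquad C\alpha^2,
\end{equation}
respectively.

\begin{prop}\label{prop:riemann}
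Let $C\le M\le\alpha^{-1}$, $R\ge\alpha^{-1/2}M^4$, $\delta_2=\alpha^{1/2}/M$ and $\cI=\{j:||j|-1|\ge\delta_2,\ |j|\le M\}$. Suppose $w_k=\alpha R^{-3}|k|^{-2}(1+O(M^{-1}))$ for $|k|\ge2\delta_2$. Then
\[
R^{-3}E_\corr(w;\cI)=e_\corr+O(\alpha^2M^{-1}|\log\alpha|).
\]
If $w_k=\alpha R^{-3}|k|^{-2}$ for all $k\ne0$, then the same holds for $R^{-3}E_\corr(w)$.
\end{prop}

\pf \emph{Step 1: Removing the restriction to $\cI$.} Consider the exact Coulomb potential, on the lattice or in the continuum. Since $\delta_2\ge1/R$, the restriction removes from $L_k$ a set of measure at most $C(\delta_2+1_{|k|\ge M-1})$. As in \eqref{eq:size}, the bosonic energy changes by at most
\[
C\int\frac\alpha{|k|^2}\big(\delta_2+1_{|k|\ge M-1}\big)\min\Big\{1,\frac\alpha{|k|^2(1+|k|^2)}\Big\}dk\le C\big(\delta_2\alpha^{3/2}+\alpha^2M^{-3}\big).
\]
In the exchange energy, the terms with $|k|\ge M-1$ contribute at most $C\alpha^2/M$ by \eqref{eq:lune}. In the other removed terms we may assume, by the symmetry in $p,q$, that $p$ or $p-k$ lies within distance $\delta_2$ of the Fermi sphere. The integral of $|p+q-k|^{-2}$ over such $p$ is at most $C\delta_2|\log\delta_2|$. Bounding the denominator below by $\lambda_{k,q}$ and using \eqref{eq:lune}, we see that these terms contribute at most $C\alpha^2\delta_2|\log\delta_2|$. All these errors are $O(\alpha^2/M)$.

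\medskip
\emph{Step 2: Comparing the lattice with the continuum.} With the restriction in force, all momentum transfers and all $\lambda_{k,p}$ are at least $2\delta_2$. Move each of $k,p,q$ within its lattice cell. Then the quantities $|k|$, $|p+q-k|$, $\lambda_{k,p}$ and $\lambda_{k,p}/(\lambda_{k,p}^2+t^2)$ change by factors $1+O(M/(R\delta_2))=1+O(M^{-2})$. The modes involved move by at most $2/R$.

Let $\cI^\pm$ be the continuum sets defined with $\delta_2\mp2/R$ and $M\pm2/R$ in place of $\delta_2$ and $M$. The function $-F$ is increasing, and $-F(bx)\le-b^2F(x)$ for $b\ge1$. Therefore $-R^{-3}E_\bos(w;\cI)$ lies between $1-C/M$ times its continuum analogue for $\cI^-$ and $1+C/M$ times that for $\cI^+$. The same holds for $R^{-3}E_\ex(w;\cI)$, whose summands are positive. Step 1, which applies equally to $\cI^\pm$, and \eqref{eq:size} complete the proof.\eop

\subsection{The High-Density Expansion}

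The following computation is due to \cite{GB}. We include it with an error bound.

\begin{prop}\label{prop:expansion}
Let $a=2\pi\spin\alpha$. Then $e_\ex$ is $\spin\alpha^2/4$ times the triple integral in \eqref{eq:B}, and
\[
e_\bos=a^2\bigg[\int_0^\infty I_0^2\Big(\log(aI_0)-\frac12\Big)du-2\int_0^\infty\frac{d\kappa}\kappa\int_0^\infty\big(I_\kappa^2-1_{\kappa<1}I_0^2\big)du\bigg]+O(a^{5/2}).
\]
\end{prop}

\pf The first claim follows from $\lambda_{k,p}+\lambda_{k,q}=2k\cdot(p+q-k)$. For the second, let $\kappa=|k|$ and $t=2\kappa u$. Slicing the lune by the planes $\lambda_{k,p}=2\kappa y$ gives $\Pi_k(t)=a\kappa^{-2}I_\kappa(u)$. Hence
\[
e_\bos=4\int_0^\infty\kappa^3\int_0^\infty F\big(a\kappa^{-2}I_\kappa(u)\big)\,du\,d\kappa .
\]
We have $I_0(u)=\int_0^1\frac{y^2dy}{y^2+u^2}$, which is comparable to $(1+u^2)^{-1}$. From the definition of $I_\kappa$,
\[
|I_\kappa-I_0|\le\frac{C\kappa}{1+u^2}\quad(\kappa\le1),\qquad I_\kappa\le\frac C{\kappa^2+u^2}\quad(\kappa\ge1).
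\]
Let $G(x)=F(x)+x^2/2$, so that $0\le G'(x)\le\min\{x,x^2\}$. On $\kappa\ge1$, dropping $G$ costs $O(a^3)$. On $\kappa\le1$, replacing $G(a\kappa^{-2}I_\kappa)$ by $G(a\kappa^{-2}I_0)$ costs at most $Ca^2\int_0^1\min\{1,a\kappa^{-2}\}d\kappa\le Ca^{5/2}$. The quadratic terms left over give the double integral in the statement. Finally, with $b=aI_0(u)$,
\[
4\int_0^1\kappa^3F(b\kappa^{-2})\,d\kappa=\log(1+b)-b-b^2\log\frac{1+b}b=b^2\Big(\log b-\frac12\Big)+O(b^3).
\]
Integrating over $u$ gives the first term.\eop

\begin{thebibliography}{99}
\bibitem{Be} J.~S. Bell, On a conjecture of C.~N. Yang, Phys. Lett. 2 (1962), 116.
\bibitem{BLPS} N. Benedikter, S. Lill, M. Porta, B. Schlein, Upper bound on the correlation energy of a dense Fermi gas in the thermodynamic limit, arXiv:2610.25262.
\bibitem{BNPSS1} N. Benedikter, P.~T. Nam, M. Porta, B. Schlein, R. Seiringer, Optimal upper bound for the correlation energy of a Fermi gas in the mean-field regime, Commun. Math. Phys. 374 (2020), 2097--2150.
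\bibitem{BNPSS2} N. Benedikter, P.~T. Nam, M. Porta, B. Schlein, R. Seiringer, Correlation energy of a weakly interacting Fermi gas, Invent. Math. 225 (2021), 885--979.
\bibitem{BPSS} N. Benedikter, M. Porta, B. Schlein, R. Seiringer, Correlation energy of a weakly interacting Fermi gas with large interaction potential, Arch. Ration. Mech. Anal. 247 (2023); arXiv:2106.13185.
\bibitem{BP} D. Bohm, D. Pines, A collective description of electron interactions III, Phys. Rev. 92 (1953), 609--625.
\bibitem{Br} M. Brooks, Diagonalizing Bose gases in the Gross--Pitaevskii regime and beyond, preprint (2023).
\bibitem{CM} W.~J. Carr, A.~A. Maradudin, Ground-state energy of a high-density electron gas, Phys. Rev. 133 (1964), A371.
\bibitem{Ch} M.~R. Christiansen, Hilbert--Schmidt estimates for fermionic 2-body operators, arXiv:2305.00834.
\bibitem{CHN1} M.~R. Christiansen, C. Hainzl, P.~T. Nam, The random phase approximation for interacting Fermi gases in the mean-field regime, Forum Math. Pi 11 (2023); arXiv:2106.11161.
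\bibitem{CHN2} M.~R. Christiansen, C. Hainzl, P.~T. Nam, The Gell-Mann--Brueckner formula for the correlation energy of the electron gas: a rigorous upper bound in the mean-field regime, Commun. Math. Phys. 401 (2023), 1469--1529.
\bibitem{CHN3} M.~R. Christiansen, C. Hainzl, P.~T. Nam, The correlation energy of the electron gas in the mean-field regime, arXiv:2405.01386.
\bibitem{FGHP} M. Falconi, E.~L. Giacomelli, C. Hainzl, M. Porta, The dilute Fermi gas via Bogoliubov theory, Ann. Henri Poincar\'e 22 (2021), 2283--2353.
\bibitem{Fr} D.~L. Freeman, Coupled-cluster expansion applied to the electron gas: inclusion of ring and exchange effects, Phys. Rev. B 15 (1977), 5512.
\bibitem{GB} M. Gell-Mann, K.~A. Brueckner, Correlation energy of an electron gas at high density, Phys. Rev. 106 (1957), 364--368.
\bibitem{GHNS} E.~L. Giacomelli, C. Hainzl, P.~T. Nam, R. Seiringer, The Huang--Yang conjecture for the low-density Fermi gas, preprint (2025).
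\bibitem{GS} G.~M. Graf, J.~P. Solovej, A correlation estimate with applications to quantum systems with Coulomb interactions, Rev. Math. Phys. 6 (1994), 977--997.
\bibitem{HPR} C. Hainzl, M. Porta, F. Rexze, On the correlation energy of interacting fermionic systems in the mean-field regime, Commun. Math. Phys. 374 (2020), 485--524.
\bibitem{Kr} E. Kr\"atzel, Lattice Points, Kluwer, 1988.
\bibitem{Le} M. Lewin, Geometric methods for nonlinear many-body quantum systems, J. Funct. Anal. 260 (2011), 3535--3595.
\bibitem{LN} E.~H. Lieb, H. Narnhofer, The thermodynamic limit for jellium, J. Stat. Phys. 12 (1975), 291--310.
\bibitem{Ma} W. Macke, \"Uber die Wechselwirkungen im Fermi-Gas, Z. Naturforsch. 5a (1950), 192--208.
\bibitem{OMS} L. Onsager, L. Mittag, M.~J. Stephen, Integrals in the theory of electron correlations, Ann. Physik 18 (1966), 71--77.
\bibitem{SBFB} K. Sawada, K.~A. Brueckner, N. Fukuda, R. Brout, Correlation energy of an electron gas at high density: plasma oscillations, Phys. Rev. 108 (1957), 507--514.
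\end{thebibliography}
\end{document}
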